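\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}

\title[Hecke support of local Shimura varieties]
{On the Hecke support of the cohomology of local Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\fa{\mathfrak a}
\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\bC{\mathbf C}
\newcommand\bF{\mathbf F}
\newcommand\bQ{\mathbf Q}
\newcommand\bZ{\mathbf Z}
\newcommand\bV{\mathbb V}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
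\newcommand\cS{\mathcal S}
\newcommand\cU{\mathcal U}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\cZ{\mathcal Z}
\newcommand\sH{\mathsf H}
\newcommand\sT{\mathsf T}
\newcommand\sW{\mathsf W}
\newcommand\tW{\widetilde{\mathsf W}}
\newcommand{\ov}{\overline}
\newcommand{\Qlb}{\ov{\bQ}_\ell}
\newcommand{\Zlb}{\ov{\bZ}_\ell}
\newcommand{\Flb}{\ov{\bF}_\ell}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\EP}{EP}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mant}{Mant}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
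\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\semi}{\mathrm{ss}}

\begin{document}

\begin{abstract}
We determine the mod $\ell$ spherical Hecke eigensystems that occur in the cohomology of a local Shimura variety. They are the reductions of the unramified $L$-parameters that become relevant for $J_b$ once a monodromy operator is added. This turns a vanishing theorem of Koshikawa for general linear groups into a necessary and sufficient condition, valid for all quasi-split groups, all cocharacters and all primes $\ell\neq p$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Local vanishing and non-vanishing}
Fix a $p$-adic field $F$ whose residue field has $q$ elements, and a completed algebraic closure $C$. Let $G$ be a quasi-split connected reductive group over $F$, with a Borel subgroup and a maximal torus $T$ in it. Let $K\subset G(F)$ be a parahoric subgroup that is special over $\breve F$, for example a hyperspecial subgroup.

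Given a conjugacy class $\mu$ of cocharacters and $b\in B(G,\mu)$, we write $\cM_{(G,b,\mu),K}$ for the moduli space of local shtukas over $C$ \cite[Lecture 23]{SW}, with the sign of $\mu$ chosen so that it is nonempty. It carries the Satake sheaf $\cS_\mu$ of the Weyl module $V_\mu$ over $\bZ_\ell$, for $\ell\neq p$. Put $d=\langle 2\rho_G,\mu\rangle$. If $\mu$ is minuscule, the space is a local Shimura variety and $\cS_\mu=\bZ_\ell[d]$. The groups $H^i_c(\cM_{(G,b,\mu),K},\cS_\mu)$ of \cite[IX.3]{FS} have commuting actions of $J_b(F)$ and of $H_K=\bZ_\ell[K\backslash G(F)/K]$.

A character $\chi$ of $T(F)$ has an $L$-parameter $\varphi_\chi\colon W_F\to{}^LT\subset{}^LG$. We call $\varphi_\chi$ \emph{unramified} if $\chi$ is trivial on the parahoric subgroup of $T(F)$. Fix an isomorphism $\Qlb\cong\bC$, and with it $q^{1/2}$. By the Satake isomorphism, a character $\lambda_\fm\colon H_K\to\Flb$ with kernel $\fm$ corresponds to a Weyl orbit of such $\chi$ with values in $\Flb^\times$. Let $\rho_\fm$ be the resulting parameter. An \emph{unramified lift} of $\rho_\fm$ is an unramified $\varphi_{\widetilde\chi}$, where $\widetilde\chi$ has values in $\Zlb^\times$ and lifts a member of this orbit.

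A \emph{Levi datum for $b$} is a standard Levi subgroup $L\subset G$ with a basic element $b_L\in B(L)$ mapping to $b$. The groups $J_{b_L}$ are exactly the Levi subgroups of $J_b$ (Lemma \ref{Levi}). We say that $\rho_\fm$ is \emph{$b$-relevant} if there are a Levi datum $(L,b_L)$ for $b$ and a \emph{discrete} $L$-parameter $\phi\colon W_F\times\SL_2\to{}^LL(\Qlb)$ such that
\[
\phi^{\semi}\colon w\mapsto\phi\bigl(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2})\bigr)
\]
is an unramified lift of $\rho_\fm$.

\begin{thm}\label{main}
The localized cohomology
\[
H^i_c(\cM_{(G,b,\mu),K},\cS_\mu)_\fm
\]
is nonzero for some integer $i$ if and only if $\rho_\fm$ is $b$-relevant.
\end{thm}

In particular, the set of eigensystems that occur does not depend on $\mu$.

For unramified $G$, call $\rho_\fm$ \emph{generic} if $q$ is not an eigenvalue of $\rho_\fm(\Frob_F)$ on $\widehat{\mathfrak g}/\widehat{\mathfrak t}$.

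\begin{cor}\label{generic}
Let $G$ be unramified and $\rho_\fm$ generic. Then $H^i_c(\cM_{(G,b,\mu),K},\cS_\mu)_\fm$ vanishes for all $i$ if and only if $J_b$ is not quasi-split.
\end{cor}

For products of general linear groups and minuscule $\mu$, the vanishing in Corollary \ref{generic} is Koshikawa's theorem \cite[1.1]{Kos}, a local counterpart of the work of Caraiani--Scholze \cite{CS}. His argument was extended by Hamann and Hamann--Lee to groups for which the Fargues--Scholze correspondence is known to agree with a classical one; see \cite{HL}. Yang--Zhu \cite{YZ} study the generic part for general unramified groups on the special fiber, using the unipotent categorical correspondence of \cite{Zhu} and assuming that $\ell$ exceeds the Coxeter number. The transfer of their results to local Shimura varieties in \cite{GHILZ} depends on a linearity conjecture. For general linear groups there are also a quantitative form of generic vanishing \cite{ACHTW} and vanishing results for some non-generic eigensystems \cite{Liu,Ngu}. We do not know of an earlier determination of the whole support for general $(b,\mu)$, even for $\GL_n$.

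\subsection{Examples and application to Shimura varieties}
In the setting of \cite{Kos}, we also find the first degree in which an eigensystem appears.

\begin{cor}\label{GLn}
Let $G=\GL_n$, let $\mu$ be minuscule, and let $h_1,\dots,h_r$ be the dimensions of the simple summands of the isocrystal $b$. Then $H^*_c(\cM_{(G,b,\mu),K},\bZ_\ell)_\fm\neq0$ if and only if the multiset of eigenvalues of $\rho_\fm(\Frob_F)$ has the form
\[
\bigsqcup_{j=1}^r\{a_j,qa_j,\dots,q^{h_j-1}a_j\},\qquad a_j\in\Flb^\times .
\]
For every such $\fm$, the lowest nonzero degree is $2d-2\dim X_\mu(b)$, where $X_\mu(b)$ is the affine Deligne--Lusztig variety.
\end{cor}

Here only the minimal Levi subgroup of $J_b$ matters. This fails for other groups.

\begin{cor}\label{GSp6}
Let $G=\GSp_6$, let $\mu$ be the Siegel cocharacter, and let $b$ be basic. Then $H^*_c(\cM_{(G,b,\mu),K},\bZ_\ell)_\fm\neq0$ if and only if the eigenvalues of $\rho_\fm(\Frob_F)$ in the $7$-dimensional standard representation are
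\[
\{1,q^{\pm1},a^{\pm1},(qa)^{\pm1}\}\ \text{ for some }a\in\Flb^\times,\qquad\text{or}\qquad\{1,-1,-1,-q^{\pm1},-q^{\pm2}\}.
\]
\end{cor}

The first family comes from the minimal Levi subgroup. The last multiset lies outside this family if $\ell\nmid2(q^4-1)(q^3+1)$.

Theorem \ref{main} also applies to Mantovan's formula. For a PEL Shimura variety of type A or C with hyperspecial level at $p$, the graded piece indexed by $b$ in \cite[7.1]{Kos} vanishes after localization at $\fm_p$ unless $\rho_{\fm_p}$ is $b$-relevant. This includes Siegel modular varieties of any genus, for every $\ell\neq p$.

We now outline the proof. As in \cite{Kos}, excursion operators relate the action of $H_K$ to the Fargues--Scholze parameters of representations of $J_b(F)$. We do not assume that these parameters agree with the classical ones, and we obtain what we need in three steps.

First, we compare the cohomology at parahoric level with the homology of nearby cycles on affine Deligne--Lusztig varieties (Theorem \ref{comparison}). For this we put Gleason's local model correspondence \cite{Gle} in families and use the nearby cycles of \cite{AGLR}. A related comparison for local models is due to Gleason--Louren\c co \cite{GL}.

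Second, the reduction method of He \cite{He14} shows that only unipotent representations of $J_b(F)$ occur. It also computes their Euler multiplicities in terms of Deligne--Lusztig characters (Theorem \ref{Euler}).

Third, we rule out cancellation in this formula (Proposition \ref{key}). By the character formula of Hansen--Kaletha--Weinstein \cite{HKW}, the sum of the multiplicities over a packet of supercuspidal representations, weighted by formal degrees, equals $c\dim V_\mu$ with $c$ independent of $\mu$. We compute $c$ by averaging over $\mu$. Each representation contributes its formal degree times the value at $1$ of its formal degree as a rational function of $q$, and all these products are positive. The nonvanishing of $c$ gives both directions of Theorem \ref{main}. Varying $\mu$ in the formula of \cite{HKW} is an idea used by Fu \cite{Fu} to prove stability, and the rational functions are those of \cite{Ree,CO}.

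\section{Unipotent representations}
Let $H$ be a connected reductive group over $F$, with maximal split central torus $A_H$ and semisimple $F$-rank $r_H$. For a parahoric subgroup $P$, let $P^+$ be its pro-unipotent radical and $\ov P=P/P^+$ the associated finite reductive group.

An irreducible smooth $\Qlb$-representation $\tau$ of $H(F)$ is \emph{unipotent} if some $\tau^{P^+}$ contains a unipotent representation of $\ov P$. We recall from \cite{MP,Lus95} that these representations form a finite union of Bernstein components, and that $\tau$ is unipotent if and only if its supercuspidal support is. If $\tau$ is supercuspidal, then $\tau^{P^+}$ is cuspidal for maximal $P$ and zero for all other $P$.

Let $\cO$ be the ring of integers of a finite extension of $\bQ_\ell$ that splits all the groups $\ov P$. Put
\[
\Pi_H=\bigoplus_{(P,\eta)}\cInd_P^{H(F)}\eta^\circ .
\]
Here $P$ runs over the conjugacy classes of parahoric subgroups, $\eta$ runs over the irreducible unipotent representations of $\ov P$, and $\eta^\circ$ is a stable $\cO$-lattice in $\eta$. Let $\cU_H$ be the Serre subcategory of smooth $\cO[H(F)]$-modules generated by $\Pi_H$. Its objects are finitely generated, since finitely generated smooth modules are noetherian \cite[1.2, 1.4]{DHKM}.

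\begin{lem}\label{DL}
Let $Y$ be a Deligne--Lusztig variety in the flag variety of $\ov P$, and let $M$ be a cohomology group of $R\Hom(R\Gamma_c(Y,\cO),\cO)$. Then $\cInd_P^{H(F)}M$ belongs to $\cU_H$.
\end{lem}

\begin{proof}
The torsion-free quotient of $M$ embeds in a sum of lattices $\eta^\circ$. The torsion lies in the unipotent blocks \cite[9.3]{BR}. So it is enough to show that a simple module in a unipotent block occurs in the reduction of some $\eta^\circ$. We recall the standard argument, which goes back to Hiss.

Let $\Phi$ be the character of the projective cover. The regular character is a linear combination of Deligne--Lusztig characters, so $\langle\Phi,R_{\ov S}(\theta)\rangle\neq0$ for some $(\ov S,\theta)$. By \cite{BM}, $\theta$ has $\ell$-power order. Hence $R_{\ov S}(\theta)$ and $R_{\ov S}(1)$ agree on $\ell$-regular elements, and $\langle\Phi,R_{\ov S}(1)\rangle\neq0$. Now apply Brauer reciprocity.
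\end{proof}

Let $S\subset H$ be an $F$-torus that is a maximal split torus over $\breve F$, and let $A_S$ be its maximal $F$-split subtorus. The Frobenius-fixed points in the apartment of $S$ form a nonempty affine space. If $x$ is such a point, then $S$ reduces to a maximal torus $\ov S$ of $\ov P_x$. For an admissible representation $\tau$, set
\[
m(\tau,S)=\langle\tau^{P_x^+},R^{\ov P_x}_{\ov S}(1)\rangle .
\]
By transitivity of Deligne--Lusztig induction, this number is unchanged when $x$ moves into the closure of its facet. It is therefore independent of $x$. It is invariant under unramified twists of $\tau$, and it vanishes if $\tau$ is irreducible and not unipotent.

\begin{lem}\label{Mackey}
\begin{enumerate}
\item If $\tau$ is supercuspidal and $A_S\neq A_H$, then $m(\tau,S)=0$.
\item Let $Q\subset H$ be a parabolic subgroup and $\tau$ an admissible representation of its Levi quotient. Then the normalized induction satisfies
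\[
m(i_Q^H\tau,S)=\sum_{Q'}m(\tau',S).
\]
Here $Q'$ runs over the $H(F)$-conjugates of $Q$ containing $S$, and $\tau'$ is the transport of $\tau$ to the Levi factor of $Q'$ containing $S$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $x$ generic among the fixed points. Then $A_S$ reduces to the maximal split central torus of $\ov P_x$. So $P_x$ is maximal only if $A_S=A_H$, which proves (1). Moreover, $\ov S$ is elliptic in $\ov P_x$, so $R_{\ov S}(1)$ is orthogonal to every representation that is Harish-Chandra induced from a proper Levi subgroup.

Choose a maximal split torus $A'\supset A_S$ whose apartment contains $x$. The $P_x$-orbits of conjugates of $Q$ correspond to the $(N_H(A')\cap P_x)$-orbits of conjugates $Q'$ containing $A'$. By Mackey's formula, $(i_Q^H\tau)^{P_x^+}$ is the sum over these orbits of the Harish-Chandra inductions of $(\tau')^{Q'\cap P_x^+}$ from the image of $Q'\cap P_x$ in $\ov P_x$. This image is all of $\ov P_x$ exactly when $Q'$ is defined by a cocharacter of $A_S$, that is, when $S\subset Q'$. Such a $Q'$ is fixed by $N_H(A')\cap P_x$, because this group centralizes $A_S$. This proves (2).
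\end{proof}

Let $P$ be maximal, and choose $S$ so that $\ov S$ is maximally split in $\ov P$. Let $\bV$ be the vector space underlying the reduced apartment of $S$ over $\breve F$. The absolute Weyl group $\sW_P$ of $\ov P$ acts on $\bV$, and Frobenius acts by an automorphism $\theta$ of finite order. Write $R_y$ for the unipotent Deligne--Lusztig character attached to $y\in\sW_P$. If $\eta$ is cuspidal and $\langle\eta,R_y\rangle\neq0$, then $y\theta$ has no nonzero fixed vector in $\bV$. Hence
\[
D_\eta(z)=\frac1{|\sW_P|}\sum_{y\in\sW_P}\frac{\langle\eta,R_y\rangle}{\det(z-y\theta\mid\bV)}
\]
has no pole in $[1,\infty)$.

\begin{lem}\label{positive}
If $\eta$ is irreducible, cuspidal and unipotent, then $(-1)^{r_H}D_\eta(1)>0$.
\end{lem}

\begin{proof}
Write the order polynomial of $(\bV,\sW_P\theta)$ as $z^No(z)$, where $o$ is a product of cyclotomic polynomials. For every $y$ that contributes to $D_\eta$, the degree of $R_y$ is $(-1)^{r_H}o(q)/\det(q-y\theta\mid\bV)$. Therefore $(-1)^{r_H}o(z)D_\eta(z)$ is the degree polynomial of $\eta$, whose value at $q$ is $\dim\eta$. This polynomial divides the order polynomial of the adjoint group of $\ov P$ (\cite{Lus84}, \cite[\S2.3]{GM}), and hence divides $z^No(z)$. So $D_\eta$ has no zero in $[1,\infty)$, and its sign at $1$ equals its sign at $q$.
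\end{proof}

\section{Lemmas on $L$-parameters}
We return to the setting of Theorem \ref{main}. Write $J=J_b$, and let $\sigma$ be the Frobenius of $\breve F$.

\begin{lem}\label{Levi}
If $(L,b_L)$ is a Levi datum for $b$, then $J_{b_L}$ is a Levi subgroup of $J$. Every Levi subgroup of $J$ arises in this way.
\end{lem}

\begin{proof}
If $b=b_L\in L(\breve F)$, then $J_{b_L}$ is the centralizer of $A_L$ in $J$. Conversely, consider the centralizer in $J$ of an $F$-cocharacter $\nu$. For large and divisible $N$, it is the centralizer in $G_{\breve F}$ of $\nu'=\nu+N\nu_b$, and $\nu'$ is fixed by $\mathrm{Ad}(b)\sigma$. After $\sigma$-conjugating $b$, we may assume that $\nu'$ is a dominant cocharacter of $T$. Then $\sigma(\nu')$ is dominant and conjugate to $\nu'$, so $\sigma(\nu')=\nu'$. The centralizer $L$ of $\nu'$ thus contains $b$, and $\nu_b$ is central in $L$.
\end{proof}

We use the following part of the local Langlands correspondence for the principal series.

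\begin{thm}[\cite{KL,Sol}]\label{discrete}
Let $L$ be a standard Levi subgroup and $\chi$ a $\Qlb$-character of $T(F)$. The principal series of $L(F)$ attached to $\chi$ has an essentially square-integrable subquotient if and only if $\varphi_\chi=\phi^{\semi}$ for a discrete $L$-parameter $\phi$ of $L$.
\end{thm}

So $b$-relevance is a condition on Iwahori-spherical discrete series of Levi subgroups. It is invariant under passing to the contragredient, and hence it does not matter whether $H_K$ acts on the left or on the right. It is also invariant under Weil restriction, as is $\cM_{(G,b,\mu),K}$ when $\mu$ is placed at one embedding of $F$. \emph{We therefore assume $F=\bQ_p$ until Theorem \ref{main} is proved.}

Enlarge $\cO$ so that it contains $p^{1/2}$ and its residue field contains the image of $\lambda_\fm$. By faithful flatness we may extend scalars to $\cO$ and regard $\fm$ as the kernel of $\lambda_\fm$ on $H_K\otimes\cO$. For an open compact subgroup $U\subset G(F)$, put
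\[
M^i_U=H^i_c(\cM_{(G,b,\mu),U},\cS_\mu)\otimes_{\bZ_\ell}\cO .
\]
Let $\cZ$ be the excursion algebra of $G$ over $\cO$, as in \cite{DHKM}. It acts on sheaves on $\Bun_G$, and so on smooth representations of $G(F)$ and $J(F)$. Its continuous characters with values in an algebraically closed field are the semisimple $L$-parameters up to conjugacy \cite[VIII.3]{FS}. We write $\varphi_\tau$ for the Fargues--Scholze parameter of an irreducible representation $\tau$. The following properties hold for every $\ell\neq p$.
\begin{enumerate}
\item[(Z1)] The $M^i_U$ are finitely generated over $J(F)$. They are the cohomology groups of the stalk at $b$ of a Hecke operator applied to $\cInd_U^{G(F)}\cO$ \cite[IX.3]{FS}. Since $\cZ$ commutes with Hecke operators \cite[IX.5]{FS}, its action on $M^i_U$ is induced by its action on $\cInd_U^{G(F)}\cO$; see \cite[\S4]{Kos}.
\item[(Z2)] The parameters are compatible with class field theory for tori, with twists, with central characters and with normalized induction \cite[I.9.6]{FS}. There is an unramified character $\delta\colon J(F)\to\Zlb^\times$ with the following property \cite[IX.7]{FS}. If $(L,b_L)$ is a Levi datum for $b$ and $\tau$ is an irreducible representation of $J_{b_L}(F)$, then $\cZ$ acts on the twist by $\delta$ of the normalized induction of $\tau$ to $J(F)$ through $\varphi_\tau\colon W_F\to{}^LL\subset{}^LG$.
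\item[(Z3)] If $M$ is a finitely generated smooth $\cO$-representation of $G(F)$ or $J(F)$, then the image of $\cZ$ in $\End(M)$ is a finitely generated $\cO$-algebra, over which $M$ is admissible. This is shown in the proof of \cite[1.2]{DHKM}, together with \cite[1.8]{DHKM}.
\end{enumerate}

Call a parameter over $\Qlb$ \emph{integral} if its character of $\cZ$ takes values in $\Zlb$. An irreducible representation is integral, that is, it has an admissible lattice, if and only if its parameter is integral. Indeed, (Z3) shows in that case that any nonzero vector generates such a lattice. Integrality is also equivalent to integrality of the supercuspidal support \cite[1.6]{DHKM}.

Let $\fn\subset\cZ$ be the preimage of $\fm$ under $\cZ\to\End(\cInd_K^{G(F)}\cO)=H_K\otimes\cO$. By (Z2), it is the kernel of the character given by $\rho_\fm$.

\begin{lem}\label{m and n}
Over any algebraically closed field, the $\widehat G$-conjugacy class of $\varphi_\chi$ determines the Weyl orbit of $\chi$. Consequently $(M^i_K)_\fm=(M^i_K)_\fn$.
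\end{lem}

\begin{proof}
Suppose that $g\in\widehat G$ conjugates $\varphi_\chi$ to $\varphi_{\chi'}$. Then $g$ is fixed by the maps $h\mapsto\varphi_{\chi'}(w)h\varphi_\chi(w)^{-1}$ for $w\in W_F$. These maps preserve $N(\widehat T)$ and respect the Bruhat decomposition $\widehat G=\bigsqcup_{n\in N(\widehat T)}\widehat Un\widehat U$. So the element $n$ with $g\in\widehat Un\widehat U$ is fixed too. Its image in the Weyl group is Galois-invariant and carries $\chi$ to $\chi'$.

By (Z3), $H_K\otimes\cO$ is finite over $\cZ$, and we have just seen that $\fm$ is its only prime above $\fn$. The second claim now follows from (Z1).
\end{proof}

\section{Tubes and nearby cycles}
Let $S\subset T$ be the maximal $\breve F$-split subtorus. We may assume that $K$ comes from its apartment, and we fix an Iwahori subgroup $\Iw\subset K$ from the same apartment. Let $\tW$ be the Iwahori--Weyl group over $\breve F$, and $t^\lambda\in\tW$ the translation attached to $\lambda\in X_*(T)$.

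In this section $K'\supset\Iw$ is any parahoric subgroup, with group scheme $\cG$ and finite Weyl group $\sW_{K'}\subset\tW$. Let $k$ be the residue field of $C$, and $\Fl=LG/L^+\cG$ the Witt vector affine flag variety over $k$. Let $\Gr$ and $\Hk$ be the Beilinson--Drinfeld Grassmannian and the local Hecke stack of $\cG$ over $\Spd\cO_C$. For a perfect $k$-scheme or ind-scheme $Z$, we write $Z^\diamond$ and $\ov Z$ for the v-sheafifications of
\[
\Spa(R,R^+)\mapsto Z(R^+),\qquad\Spa(R,R^+)\mapsto Z(\ov R),\quad\text{where }\ov R=R^+/R^{\circ\circ}.
\]
We regard $Z^\diamond$ as lying over the closed point of $\Spd\cO_C$.

Fix $n\geq1$. Let $j$ be the inclusion of the generic fiber of $\Hk$, and put $\cA=Rj_*\mathbf D(\cS_\mu/\ell^n)$. The Verdier dual appearing here is the Satake sheaf of the dual Weyl module of highest weight $\mu$.

\begin{thm}[{\cite[\S6]{AGLR}}]\label{nearby}
The complex $\cA$ is universally locally acyclic. It is supported on the local model $\mathrm M_\mu\subset\Gr$, a closed subsheaf that is proper over $\Spd\cO_C$ and whose special fiber is the $\mu$-admissible locus. The special fiber of $\cA$ is the analytification of $\Psi/\ell^n$, for an $L^+\cG$-equivariant constructible $\bZ_\ell$-complex $\Psi$ on $\Fl$ independent of $n$. The compactly supported cohomology of $\Psi[1/\ell]$ on the semi-infinite orbit through $w\in\tW/\sW_{K'}$ is the sum of the weight spaces $V_\mu(\lambda)[1/\ell]$ with $t^\lambda\in w\sW_{K'}$, placed in degree $\langle2\rho_G,\lambda\rangle$.
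\end{thm}

A regular cocharacter acts on this semi-infinite orbit with $w$ as its only fixed point, and it preserves the Schubert cells. So the Euler characteristic of the stalk of $\Psi$ at $w$ is
\begin{equation}\label{stalk}
\chi(\Psi_w)=(-1)^d\sum_{\lambda:\ t^\lambda\in w\sW_{K'}}\dim V_\mu(\lambda).
\end{equation}
Let $\Psi_b$ be the pullback of $\Psi$ along the $J(F)$-invariant map $\Fl\to[L^+\cG\backslash\Fl]$ given by $x\mapsto x^{-1}b\sigma(x)$.

\begin{thm}\label{comparison}
There are $J(F)$-equivariant isomorphisms, compatible as $n$ varies,
\[
H^i_c(\cM_{(G,b,\mu),K'},\cS_\mu/\ell^n)\cong\varinjlim_Z\Hom\bigl(H^{-i}(Z,\Psi_b/\ell^n),\bZ/\ell^n\bigr),
\]
where $Z$ runs over the quasicompact closed subschemes of $\Fl$.
\end{thm}

We begin by choosing coordinates. For a perfect ring $D$ and $f=(f_1,\dots,f_r)\in D^r$, set
\[
W_f(D)=W(D)/\bigl([f_i^{1/p^m}]:1\leq i\leq r,\ m\geq0\bigr).
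\]
This ring is henselian along $p$, and its $p$-adic completion is $W(D/\sqrt{(f)})$. It has no $p$-torsion. Indeed, it is $H_0$ of $W(D)\otimes^L_{\bZ[X_1^{1/p^\infty},\dots,X_r^{1/p^\infty}]}\bZ$, and the derived reduction of this complex modulo $p$ is discrete \cite[3.16]{BS}.

For an affinoid perfectoid $\Spa(R,R^+)$ over $\Spd\cO_C$, the ring $W_\varpi(R^+)$ does not depend on the pseudo-uniformizer $\varpi$. The element $\xi=p-[p^\flat]$ maps to $p$ in it. The surjection $W(R^+)\to W_\varpi(R^+)$ is henselian, and $\cG$ is smooth and affine. Hence:
\begin{equation}\label{lifting}
\parbox{0.85\textwidth}{An element of $G(W_\varpi(R^+)[1/p])$ whose image lies in $\cG(W(\ov R))$ comes from $\cG(W(R^+))$.}
\end{equation}

Let $\cX$ be the moduli space over $\Spd\cO_C$ of $\cG$-shtukas with one leg, framed by $b$, with no bound imposed \cite[25.1]{SW}. It has a $J(F)$-invariant map to $\Hk$. The part of its generic fiber bounded by $\mu$ is $\cM_{(G,b,\mu),K'}$. The next lemma is essentially contained in \cite{Gle}.

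\begin{lem}\label{coordinates}
The v-sheaf $\Gr$ is the sheafification of $\cG(W(R^+)[1/\xi])/\cG(W(R^+))$. The v-sheaf $\cX$ is the sheafification of the set of pairs
\[
(g,x)\in\cG(W(R^+)[1/\xi])\times G(W_\varpi(R^+)[1/p])
\]
such that $g$ maps to $x^{-1}b\sigma(x)$, modulo the free action $(g,x)h=(h^{-1}g\sigma(h),xh)$ of $\cG(W(R^+))$.
\end{lem}

\begin{proof}
Products of points form a basis of the v-topology. Over such a space, the ring of functions on $\cY_{[0,\infty]}$ is $W(R^+)$, and every $\cG$-torsor on $\cY_{[0,\infty]}$ is trivial. These are theorems of Kedlaya and Ansch\"utz \cite{Ans}, in the form given in \cite{Gle}. The torsor underlying a point of $\Gr$ or $\cX$ extends to $\cY_{[0,\infty]}$ by means of its trivialization near $\infty$. This gives the claim for $\Gr$. It also describes $\cX$ by pairs $(g,\iota)$ with $g=\iota^{-1}b\sigma(\iota)$, where $\iota\in G(B_r)$ for some large $r$ and
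\[
B_r=W(R^+)\langle[\varpi]/p^r\rangle[1/p].
\]

It remains to show that $x$ lifts uniquely to such an $\iota$. After replacing $\varpi$ by a root, we may assume that $\varpi$ divides $p^\flat$, and that $x$ and the relation $g=x^{-1}b\sigma(x)$ are defined over $B_r/[\varpi]=(W(R^+)/[\varpi])[1/p]$. For $r\geq2$, the element $\xi$ is a unit in $B_r$. In any representation of $G$, the map $\iota\mapsto b\sigma(\iota)g^{-1}$ preserves the set of matrices over $B_r$ lifting $x$. After $m$ iterations, the difference of two lifts is divisible by $p^{rp^m-O(m)}$ in the ring of definition. So the map has a unique fixed point in this set. By uniqueness, the fixed points are compatible with morphisms and tensor products of representations, and so they define $\iota\in G(B_r)$.
\end{proof}

Reducing $g$, respectively $x$, to $W(\ov R)[1/p]$ defines specialization maps $\Gr\to\ov\Fl$ and $\cX\to\ov\Fl$. For a perfect scheme $Z$ over $\Fl$, put $\cX_Z=\cX\times_{\ov\Fl}\ov Z$. There is a natural map $Z^\diamond\to\cX_Z$, given by $x\mapsto(x^{-1}b\sigma(x),x)$. If $Z\subset\Fl$ is closed and quasicompact, then $\cX_Z$ is open in $\cX$, since it is v-locally the locus where finitely many functions are topologically nilpotent.

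In the same way, a quasicompact closed subscheme $U\subset\mathbb A^N\times\Fl$ defines an open subsheaf $\cN_U$ of $(\mathbb A^N)^\diamond\times_{\Spd k}\Gr$, which contains $U^\diamond$. Here $\mathbb A^N$ is the perfect affine space. We denote generic fibers by a subscript $C$, and all pullbacks of $\cA$ by $\cA$.

\begin{lem}\label{tube}
The restriction maps
\[
R\Gamma(\cN_{U,C},\cA)\leftarrow R\Gamma(\cN_U,\cA)\to R\Gamma(U^\diamond,\cA)
\]
are isomorphisms.
\end{lem}

\begin{proof}
By smooth base change, $\cA=Rj_*j^*\cA$ holds on $\cN_U$. This settles the first map.

For the second, let $\Delta=\Spd k[\![x_0,\dots,x_r]\!]$. The cohomology of any \'etale complex on $\Delta$ is its stalk at the origin \cite[IV.5.3, V.4.3]{FS}. By base change \cite[17.6]{Sch}, it follows that
\begin{equation}\label{henselian}
R\Gamma(E,\cF)=R\Gamma(h^{-1}(0),\cF)
\end{equation}
for every qcqs map $h\colon E\to\Delta$ and every bounded below \'etale complex $\cF$ on $E$.

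Cover the generic fiber of $\mathrm M_\mu$ by a product of points $\Spa(R,R^+)$. Cover the admissible locus by an affine \'etale scheme $\Spec D_1$ that lifts to $LG$. Give $D'=R^+\times D_1$ the $p^\flat$-adic topology. By Lemma \ref{coordinates}, the two covers come from an element of $\cG(W(D')[1/\xi])$, and hence from a map $\Spd D'\to\Gr$. Its base change to $\mathrm M_\mu$ is qcqs and surjective on points, so it is a v-cover. Thus
\[
E'=E\times_\Gr\Spd D'\longrightarrow E:=\cN_U\times_\Gr\mathrm M_\mu
\]
is a qcqs v-cover.

Choose $f_1,\dots,f_r\in D'[X_1^{1/p^\infty},\dots,X_N^{1/p^\infty}]$ that cut out the preimage of $U$ modulo $\sqrt{(p^\flat)}$. Then $E'$ is closed in the v-sheaf of the $(p^\flat,f_1,\dots,f_r)$-adic completion of this ring. So $(p^\flat,f_1,\dots,f_r)$ defines a qcqs map $E'\to\Delta$, whose fiber over the origin is the preimage of $U^\diamond$. Therefore \eqref{henselian} applies to every term of the \v Cech nerve of $E'\to E$. Since $\cA$ is supported on $E$, we conclude by descent.
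\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
We claim that the restriction maps
\begin{equation}\label{restriction}
R\Gamma(\cX_{Z,C},\cA)\leftarrow R\Gamma(\cX_Z,\cA)\to R\Gamma(Z^\diamond,\cA)
\end{equation}
are isomorphisms for every quasicompact closed $Z\subset\Fl$.

This implies the theorem. As $Z$ is perfectly proper, the right term is $R\Gamma(Z,\Psi_b/\ell^n)$ by \cite[\S27]{Sch}, and its cohomology groups are finite. The left term is the dual of $R\Gamma_c(\cX_{Z,C},\cS_\mu/\ell^n)$. The maps are natural in $Z$, in $n$ and for the action of $J(F)$, and the open subsheaves $\cX_Z$ exhaust $\cX$. So we may dualize and pass to the colimit.

An \'etale cover $U\to Z$ induces v-covers $\ov U\to\ov Z$ and $U^\diamond\to Z^\diamond$, compatibly with fiber products. By descent, it is enough to prove the claim with $Z$ replaced by an affine scheme $U=\Spec D$, \'etale over $Z$, that lifts to $LG$. Write $D=\widetilde D/\sqrt{(f)}$, where $\Spec\widetilde D=\mathbb A^N$. By Beauville--Laszlo gluing and the henselian property, $U\to\Fl$ is represented by an element $x\in G(W_f(\widetilde D)[1/p])$. Put $\beta=x^{-1}b\sigma(x)$, and embed $U$ in $\mathbb A^N\times\Fl$ as the graph of $\beta$.

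Let $\mathcal B$ be the v-sheaf of $k$-algebra maps $y\colon\widetilde D\to R^+$ that send each $f_i$ into $R^{\circ\circ}$. Such a map induces $W_f(\widetilde D)\to W_\varpi(R^+)$. Let $\cP$ be the v-sheaf of pairs $(y,g)$, where $y\in\mathcal B$ and $g\in\cG(W(R^+)[1/\xi])$ lifts $y(\beta)$. Consider
\[
\cX_U\longleftarrow\cX\times_{\ov\Fl}\mathcal B\longleftarrow\cP\longrightarrow\cN_U,
\]
where $(y,g)$ is sent to $((g,y(x)),y)$ and to $(y,g)$, respectively. The left map is a torsor under $(R^{\circ\circ})^N$, because $\mathcal B\to\ov U$ is. The other two maps are torsors under
\[
\Gamma=\ker\bigl(\cG(W(R^+))\to\cG(W_\varpi(R^+))\bigr),
\]
acting on $g$ by $\sigma$-conjugation and by right translation, respectively. Indeed, they are v-locally surjective by Lemma \ref{coordinates} and \eqref{lifting}, and Lemma \ref{coordinates} identifies their fibers.

Using \'etale coordinates along the unit section of $\cG$, we can identify the sheaf of sets $\Gamma$ with $\bigcup_m([\varpi^{1/p^m}]W(R^+))^{\dim G}$. Over an affinoid perfectoid base, $\Gamma$ and $(R^{\circ\circ})^N$ are thus increasing unions of products of closed balls. Pullback to a closed ball preserves the cohomology of bounded below \'etale complexes. By continuity, the same holds for infinite products of balls, and then for increasing unions. By v-descent, pullback along each of the three maps preserves cohomology, also on generic fibers.

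The two maps $\cP\to\Hk$ agree, as both are given by $g$. Moreover, $\beta$ defines a map $U^\diamond\to\cP$ that lifts both $U^\diamond\to\cX_U$ and $U^\diamond\to\cN_U$. So the diagram \eqref{restriction} for $U$ is isomorphic to the diagram in Lemma \ref{tube}.
\end{proof}

\section{An Euler characteristic formula}
Let $w\in\tW$, with a lift $\dot w\in G(\breve F)$. The torus $S_{\breve F}$ descends to an $F$-torus $S_w\subset J_{\dot w}$. If $\dot w$ is $\sigma$-conjugate to $b$, we obtain an isomorphism $J_{\dot w}\cong J$, unique up to conjugation by $J(F)$. For an admissible representation $\tau$ of $J(F)$, put
\[
m_\tau(w)=\begin{cases}m(\tau,S_w)&\text{if }[\dot w]=b\text{ in }B(G),\\0&\text{otherwise.}\end{cases}
\]
By Lang's theorem, this does not depend on the lift. It is invariant under $\sigma$-conjugation in $\tW$. For a representation $V$ of $\widehat G$, set
\[
e_{K'}(V,\tau)=\frac1{|\sW_{K'}|}\sum_{\lambda\in X_*(T)}\ \sum_{u\in\sW_{K'}}\dim V(\lambda)\,m_\tau(t^\lambda u).
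\]
For a finitely generated smooth $\cO[J(F)]$-module $M$, set
\[
\EP(M,\tau)=\sum_j(-1)^j\dim\Ext^j_{J(F)}(M\otimes_\cO\Qlb,\tau).
\]
This is a finite sum, and it is additive in $M$.

\begin{thm}\label{Euler}
Let $K'\supset\Iw$ be a parahoric subgroup, and let $\tau$ be an integral representation of $J(F)$ of finite length.
\begin{enumerate}
\item Each $M^i_{K'}/\ell$ belongs to $\cU_J$.
\item If $\tau$ is irreducible and not unipotent, then $\Ext^j_{J(F)}(M^i_{K'}\otimes\Qlb,\tau)=0$ for all $i$ and $j$.
\item We have $\sum_i(-1)^i\EP(M^i_{K'},\tau)=(-1)^de_{K'}(V_\mu,\tau)$.
\end{enumerate}
\end{thm}

Let $Y$ be a $J(F)$-stable locally closed subset of an affine flag variety, and let $\cF$ be an equivariant complex on it. We use the homology groups
\[
\sH_i(Y,\cF)=\varinjlim_ZH^{-i}R\Hom_{\bZ_\ell}(R\Gamma_c(Z,\cF),\cO),
\]
where $Z$ runs over the quasicompact closed subschemes of $Y$. They are smooth representations of $J(F)$, and they have long exact sequences for open--closed decompositions. We omit $\cF$ when it is $\bZ_\ell$, and we put $\EP(Y,\tau)=\sum_i(-1)^i\EP(\sH_i(Y),\tau)$. Let $X_w(b)$ be the affine Deligne--Lusztig variety of Iwahori level attached to $w\in\tW$.

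\begin{lem}\label{ADLV}
Each $\sH_i(X_w(b))$ belongs to $\cU_J$, and $\EP(X_w(b),\tau)=m_\tau(w)$.
\end{lem}

\begin{proof}
We use the results of \cite{HN} and \cite[\S\S2--4]{He14}; see \cite{HZZ} and \cite[\S3]{Zhu} for the Witt vector setting. Let $s$ be a simple affine reflection, and put $w'=sw\sigma(s)$. If $w'$ has the same length as $w$, then $X_w(b)\cong X_{w'}(b)$ equivariantly. If $w'$ is shorter, then $X_w(b)$ is the union of two equivariant pieces. The closed piece is an $\mathbb A^1$-bundle over $X_{w'}(b)$. The open piece is the complement of two disjoint equivariant sections in a $\mathbb P^1$-bundle over $X_{sw}(b)$, and so it contributes $0$ to $\EP$. Since $m_\tau(w)=m_\tau(w')$, the lemma for $w'$ and $sw$ implies the lemma for $w$.

A sequence of such moves leads from any $w$ to an element $ux$ of the following kind. The element $x$ is $\sigma$-straight, $\mathrm{Ad}(x)\sigma$ permutes the simple reflections of a standard parahoric subgroup $\breve P\subset G(\breve F)$, the element $x$ is minimal in its double coset, and $u$ lies in the Weyl group of $\breve P$. By induction on the length, we may assume $w=ux$.

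Then $[\dot w]=[\dot x]$, and $X_w(b)$ is empty unless this class is $b$. Suppose that $b=\dot x$. The group $P=J(F)\cap\breve P$ is a parahoric subgroup of $J(F)$, and
\[
X_w(b)=J(F)\times^PY_u,
\]
where $Y_u$ is the Deligne--Lusztig variety of $\ov P$ attached to $u$. Lemma \ref{DL} gives the first claim. Also $\EP(X_w(b),\tau)=\langle\tau^{P^+},R_u\rangle$. By Lang's theorem, $\dot w$ is $\sigma$-conjugate to $\dot x$ under $\breve P$, and then $S_w$ reduces to a torus of type $u$ in $\ov P$. This gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Euler}]
For $v\in\sW_{K'}\backslash\tW/\sW_{K'}$, let $X_v\subset\Fl$ be the locus where $x^{-1}b\sigma(x)$ has relative position $v$. Its preimage at Iwahori level is $\bigsqcup_{w\in v}X_w(b)$. This is the bundle of flag varieties associated with an equivariant torsor under a connected group. So there is a spectral sequence from $\sH_i(X_v)\otimes H_j(\text{fiber})$ to the homology of the preimage. In the quotient category by $\cU_J$, the lowest nonzero $\sH_i(X_v)$ would survive to the abutment. Hence Lemma \ref{ADLV} shows that all $\sH_i(X_v)$ lie in $\cU_J$, and that
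\[
|\sW_{K'}|\EP(X_v,\tau)=\sum_{w\in v}m_\tau(w).
\]

The stabilizers of $L^+\cG$ on $\Fl$ are connected, so the cohomology sheaves of $\Psi_b$ are equivariantly constant on each $X_v$. It follows that $N^i=\sH_{-i}(\Fl,\Psi_b)$ lies in $\cU_J$. Together with \eqref{stalk}, this proves all three statements with $N^i$ in place of $M^i=M^i_{K'}$.

The modules $M^i$ and $N^i$ are noetherian, so their $\ell$-power torsion is bounded. Theorem \ref{comparison} and the universal coefficient sequences therefore give an isomorphism of pro-objects $(M^i/\ell^n)_n\cong(N^i/\ell^n)_n$. In particular $M^i/\ell\cong N^i/\ell$, which proves (1).

Let $\tau^\circ$ be an admissible lattice in a model of $\tau$ over a finite extension of $\cO[1/\ell]$. A finitely generated module $M$ has a resolution by finitely generated projective modules. Hence $\Ext^j(M\otimes\Qlb,\tau)$ is obtained by extension of scalars from
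\[
\Ext^j(M,\tau^\circ)=\varprojlim_m\Ext^j(M,\tau^\circ/\ell^m)=\varprojlim_m\varinjlim_n\Ext^j(M/\ell^n,\tau^\circ/\ell^m),
\]
where $\Ext$ is taken in smooth $\cO[J(F)]$-modules. The last term depends only on the pro-object. This proves (2) and (3).
\end{proof}

The next two lemmas allow us to pass to a Levi subgroup. Fix a Levi datum $(L,b_L)$ for $b$, and take $b=b_L\in L(\breve F)$. Let $Q_G$ be the standard parabolic subgroup of $G$ with Levi factor $L$. It gives a parabolic subgroup $Q\subset J$ with Levi factor $J_{b_L}$. As $K$ is special over $\breve F$, we have $\tW=X_*(T)_{I_F}\rtimes\sW_K$. The same holds for $L$ and $K_L=K\cap L(F)$.

\begin{lem}\label{descent}
For an admissible representation $\tau$ of $J_{b_L}(F)$, we have
\[
e_K(V,i_Q^J\tau)=e_{K_L}(V|_{\widehat L},\tau).
\]
\end{lem}

\begin{proof}
Extend $m_\tau$ by zero from $\tW_L$ to $\tW$. We claim that
\[
m_{i_Q^J\tau}(w)=\sum_{v\in\sW_K/\sW_{K_L}}m_\tau(v^{-1}w\sigma(v)).
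\]
The sum in Lemma \ref{Mackey}(2) runs over the cosets $hQ(F)$, where $h\in G(\breve F)$ satisfies $h^{-1}\dot w\sigma(h)=b$ and $h^{-1}S_wh\subset Q$. We may choose $h$ in its coset so that $h^{-1}S_wh\subset J_{b_L}$. The maximal $\breve F$-split tori of $L$ are conjugate, so $h=\dot vl$ with $v\in\sW_K$ and $l\in L(\breve F)$. Then $\dot v^{-1}\dot w\sigma(\dot v)=lb\sigma(l)^{-1}$. Since $J(F)\cap Q_G(\breve F)=Q(F)$, we obtain a bijection between our cosets and the classes $v$ for which $v^{-1}w\sigma(v)$ lies in $\tW_L$ and represents $b_L$. Corresponding terms are equal, which proves the claim.

The function $t^\nu u\mapsto\dim V(\nu)$ on $X_*(T)_{I_F}\rtimes\sW_K$ is invariant under $\sigma$-conjugation by $\sW_K$. Summing the claim against it gives the lemma.
\end{proof}

\begin{lem}\label{weight}
Some weight of $V_\mu$ maps to the Kottwitz invariant $\kappa_L(b_L)$.
\end{lem}

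\begin{proof}
Since $b\in B(G,\mu)$, some $g^{-1}b\sigma(g)$ lies in $\breve K\mathrm{Adm}(\mu)\breve K$ \cite{He16}. By the Iwasawa decomposition, we may take $g\in Q_G(\breve F)$. Then $g^{-1}b\sigma(g)\in U_G(\breve F)t^\nu\breve K_L$ for some $\nu\in X_*(T)_{I_F}$, where $U_G$ is the unipotent radical of the Borel subgroup. This $\nu$ maps to $\kappa_L(b_L)$. Contracting by a regular cocharacter shows that $t^\nu$ lies in the admissible locus. So the dominant conjugate of $\nu$ is bounded by the image of $\mu$ in $X_*(T)_{I_F}$. By highest weight theory for $\widehat G^{I_F}$ \cite{Hai}, every such $\nu$ is the image of a weight of $V_\mu$.
\end{proof}

\section{Elliptic characters and formal degrees}
In this section $b$ is basic, so that $J$ is an inner form of $G$. We write $A=A_G=A_J$, and we let $\mu$ vary.

For $H=G$ or $H=J$, let $\cE(H)$ be the space of functions on the strongly regular elliptic set spanned by the characters of the irreducible representations of $H(F)/A(F)$. We use the same letter for a representation and for its image in $\cE(H)$. We need the following facts.
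\begin{enumerate}
\item[(E1)] A virtual representation vanishes in $\cE(H)$ if and only if it is a linear combination of properly induced representations (\cite{Kaz}, \cite[Appendix C]{HKW}).
\item[(E2)] The elliptic inner product $\langle\ ,\ \rangle$ on $\cE(H)$ is positive definite. Irreducible representations with different supercuspidal supports are orthogonal, and supercuspidal ones have norm $1$ \cite[III.4]{SS}.
\item[(E3)] Let $c_0(\pi)$ be the coefficient of the zero orbit in the local character expansion of $\pi$. If $\pi$ is square-integrable, then $c_0(\pi)$ is $(-1)^{r_H}$ times the ratio of the formal degrees of $\pi$ and of the Steinberg representation. For all other irreducible tempered $\pi$, it is zero. See \cite{HC,Rog,Hun}.
\end{enumerate}
Let $X$ be a regular elliptic element of the Lie algebra. By the homogeneity of nilpotent orbital integrals, the character of $\pi$ at $\exp(p^{2n}X)$ is a polynomial in $p^n$ for large $n$, with constant term $c_0(\pi)$. So $c_0$ is a linear form on $\cE(H)$.

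Suppose that $b\in B(G,\mu)$. For a representation $\tau$ of $J(F)$ of finite length, \cite{HKW} defines a virtual representation $\Mant_\mu(\tau)$ of $G(F)$ of finite length. It is the Euler characteristic of
\[
\varinjlim_UR\Hom_{J(F)}\bigl(R\Gamma_c(\cM_{(G,b,\mu),U},\cS_\mu)\otimes\Qlb,\tau\bigr).
\]
If $\tau$ is irreducible, all constituents have parameter $\varphi_\tau$, by (Z1). By \cite[6.5.2]{HKW}, $\Mant_\mu$ induces the map $\sT_\mu\colon\cE(J)\to\cE(G)$ given by
\[
(\sT_\mu f)(g)=(-1)^d\sum_{\lambda\in X_*(T_g)}\dim V_\mu(\lambda)\,f(j_\lambda(g)).
\]
Here $T_g$ is the centralizer of $g$, and $j_\lambda\colon T_g\to J$ is an admissible embedding with invariant $\lambda$.

The same theorem for the dual datum $(J,b^{-1},\mu^{-1})$ gives a map $\sT_\mu^*\colon\cE(G)\to\cE(J)$. It is defined by the same triples $(g,j_\lambda(g),\lambda)$, with the same weights. As $g$ and $j_\lambda(g)$ have isomorphic centralizers and equal discriminants, this correspondence preserves the elliptic measures. Hence $\sT_\mu^*$ is the adjoint of $\sT_\mu$. Evaluating at $\exp(p^{2n}X)$ and taking constant terms, we also find
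\begin{equation}\label{c0}
c_0(\sT^*_\mu f)=(-1)^d\dim V_\mu\cdot c_0(f)\qquad\text{for }f\in\cE(G).
\end{equation}

\begin{prop}\label{key}
Let $\varphi$ be an integral semisimple parameter, and let $\Pi_\varphi$ be the set of irreducible unipotent representations of $J(F)$ with parameter $\varphi$.
\begin{enumerate}
\item If $\varphi$ is the parameter of an Iwahori-spherical essentially square-integrable representation of $G(F)$, then $\Pi_\varphi$ is nonempty.
\item Suppose that $\Pi_\varphi$ is nonempty and consists of supercuspidal representations. Then $\Pi_\varphi$ is finite, and there is a constant $c>0$ such that
\begin{equation}\label{sum}
\sum_{\tau\in\Pi_\varphi}c_0(\tau)\,e_K(V_\mu,\tau)=c\dim V_\mu
\end{equation}
for every $\mu$ with $b\in B(G,\mu)$. Moreover, $\varphi$ is the parameter of an Iwahori-spherical essentially square-integrable representation of $G(F)$.
\end{enumerate}
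\end{prop}

\begin{proof}
In both parts, $\varphi$ determines an integral unramified character of $A(F)$. After an integral unramified twist, we may assume that this character is trivial.

(1) Let $\pi$ be the given representation, and choose $\mu$ with $b\in B(G,\mu)$. By (E3) and \eqref{c0}, we have $\sT_\mu^*\pi\neq0$. So $\langle\sT_\mu\tau,\pi\rangle\neq0$ for some irreducible $\tau$. By (E2), $\Mant_\mu(\tau)$ has a constituent with the same supercuspidal support as $\pi$. Hence $\varphi_\tau=\varphi$, and $\tau$ is integral. This constituent has Iwahori-fixed vectors, so $\tau$ is unipotent by Theorem \ref{Euler}(2).

(2) Finiteness holds because only finitely many unipotent supercuspidal representations are trivial on $A(F)$.

\emph{Step 1: an elliptic substitute for $\dim\pi^K$.} Let $I$ be the span of the characters $\Ind_{K'}^K1$ of $\ov K$, for the parahoric subgroups $\Iw\subset K'\subsetneq K$. Let $f$ be the orthogonal projection of the trivial character to $I^\perp$. Let $R$ and ${}^*R$ be Harish-Chandra induction and restriction for a proper Levi subgroup of $\ov K$. Mackey's formula gives $R({}^*Rf)\in I$, and therefore ${}^*Rf=0$. Put
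\[
\Lambda(\pi)=\langle\pi^{K^+},f\rangle=\dim\pi^K+\sum_{K'\subsetneq K}a_{K'}\dim\pi^{K'},\qquad a_{K'}\in\bQ .
\]
If $\pi$ is properly induced, then so is $\pi^{K^+}$, by the Iwasawa decomposition, and $\Lambda(\pi)=0$. By (E1), $\Lambda$ is a linear form on $\cE(G)$.

The Iwahori-spherical irreducible representations with parameter $\varphi$ span a subspace of $\cE(G)$. It has finite dimension by Lemma \ref{m and n}. Let $\Theta$ be the vector in this subspace that represents the restriction of $\Lambda$. By (E2), an irreducible $\pi$ satisfies $\langle\pi,\Theta\rangle=\Lambda(\pi)$ if $\varphi_\pi=\varphi$, and $\langle\pi,\Theta\rangle=0$ otherwise. Set $c=c_0(\Theta)$. This number does not involve $\mu$.

\emph{Step 2: proof of \eqref{sum}.} Let $\tau$ be irreducible. If $\varphi_\tau\neq\varphi$, then $\langle\sT_\mu\tau,\Theta\rangle=0$. If $\varphi_\tau=\varphi$, then $\tau$ is integral, and Theorem \ref{Euler}(3) gives
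\[
\langle\sT_\mu\tau,\Theta\rangle=\Lambda(\Mant_\mu(\tau))=(-1)^d\Bigl(e_K(V_\mu,\tau)+\sum_{K'\subsetneq K}a_{K'}e_{K'}(V_\mu,\tau)\Bigr).
\]
This vanishes unless $\tau$ is unipotent, that is, unless $\tau\in\Pi_\varphi$. In that case $\tau$ is supercuspidal. Let $\bV$ be the vector space of the reduced apartment of $S$. For $K'\subsetneq K$ and $u\in\sW_{K'}$, the map $u\sigma$ fixes a nonzero vector of $\bV$. So $e_{K'}(V_\mu,\tau)=0$ by Lemma \ref{Mackey}(1). From adjointness and (E2), we obtain
\[
\sT_\mu^*\Theta=(-1)^d\sum_{\tau\in\Pi_\varphi}e_K(V_\mu,\tau)\,\tau .
\]
Applying $c_0$ and using \eqref{c0} gives \eqref{sum}.

\emph{Step 3: averaging over $\mu$.} Fix one $\mu$ with $b\in B(G,\mu)$, and let $Q^\vee\subset X_*(T)$ be the coroot lattice. For $\tau\in\Pi_\varphi$ and $\lambda\in\mu+Q^\vee$, put
\[
h_\tau(\lambda)=\frac1{|\sW_K|}\sum_{u\in\sW_K}m_\tau(t^\lambda u).
\]
Only those $u$ with $\det(1-u\sigma\mid\bV)\neq0$ contribute. Since $m_\tau$ is invariant under $\sigma$-conjugation by translations, $h_\tau$ is periodic under $NQ^\vee$ for some $N\geq1$. Let $\ov h_\tau$ be its mean value.

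The identity \eqref{sum} holds for all dominant elements of $\mu+Q^\vee$. The characters of the corresponding representations span the same space as the orbit sums of the absolute Weyl group in $\mu+Q^\vee$. So $\sum_\tau c_0(\tau)h_\tau$ has mean $c$ on each Weyl orbit in $\mu+Q^\vee$. It then has mean $c$ on each Weyl orbit in the finite set $(\mu+Q^\vee)/NQ^\vee$, and hence
\begin{equation}\label{mean}
c=\sum_{\tau\in\Pi_\varphi}c_0(\tau)\,\ov h_\tau .
\end{equation}

\emph{Step 4: positivity.} Let $\sW_{\mathrm{af}}=\ov Q\rtimes\sW_K$ be the affine Weyl group, where the lattice $\ov Q\subset\bV$ is the image of $Q^\vee$. Let $\omega$ be the element of length zero in $\sW_{\mathrm{af}}t^\mu$. We may take $b=\dot\omega$. Put $\theta=\omega\sigma$. Then $\ov h_\tau$ is the mean of $m_\tau$ on $\sW_{\mathrm{af}}\omega$.

If $m_\tau(w)\neq0$, then $w\sigma$ has a unique fixed point in the reduced apartment. This point is $\sW_{\mathrm{af}}$-conjugate to a unique point $x$ of the closed base alcove. Since $\theta$ preserves the alcove, it fixes $x$. Moreover $\tau^{P_x^+}\neq0$, so $x$ is a vertex of the building of $J$.

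Fix such a vertex $x$, and let $\sW_x$ be its stabilizer in $\sW_{\mathrm{af}}$. The elements $w\in\sW_{\mathrm{af}}\omega$ for which $w\sigma$ fixes $x$ are the $y\omega$ with $y\in\sW_x$. They satisfy $m_\tau(y\omega)=\langle\tau^{P_x^+},R_y\rangle$. If $x$ is the only fixed point of $y\theta$, then the $\sigma$-conjugates of $y\omega$ under $\ov Q$ form a coset of $(1-y\theta)\ov Q$. This coset has density $|\sW_K|^{-1}\det(1-y\theta\mid\bV)^{-1}$ in $\sW_{\mathrm{af}}\omega$. Finally, $\sW_{\mathrm{af}}x$ consists of $|\sW_K|/|\sW_x|$ orbits under $\ov Q$, and each of them contributes the same amount. Therefore
\[
\ov h_\tau=\sum_x\frac1{|\sW_x|}\sum_y\frac{\langle\tau^{P_x^+},R_y\rangle}{\det(1-y\theta\mid\bV)}=\sum_x\sum_\eta\langle\tau^{P_x^+},\eta\rangle\,D_\eta(1).
\]
Here $y$ runs over the elements of $\sW_x$ for which the determinant is nonzero, and $\eta$ runs over the irreducible cuspidal unipotent representations of $\ov P_x$.

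As $\tau$ is unipotent, one of the multiplicities $\langle\tau^{P_x^+},\eta\rangle$ is nonzero. So $(-1)^{r_J}\ov h_\tau>0$ by Lemma \ref{positive}. Also $(-1)^{r_J}c_0(\tau)>0$ by (E3). Every term of \eqref{mean} is thus positive, and $c>0$.

\emph{Step 5: the discrete series.} By the Langlands classification and (E1), $\Theta$ is a linear combination of irreducible tempered representations that are Iwahori-spherical and have parameter $\varphi$. Since $c_0(\Theta)\neq0$, one of them is square-integrable, by (E3).
\end{proof}

\section{Proof of Theorem \ref{main}}
Now $b\in B(G,\mu)$ is arbitrary again. Call a Levi datum $(L,b_L)$ for $b$ \emph{good} if $J_{b_L}(F)$ has an integral irreducible unipotent representation whose parameter, viewed in ${}^LG$, reduces to $\rho_\fm$. By Lemma \ref{m and n}, it is enough to prove that the following are equivalent:
\begin{enumerate}
\item[(a)] $(M^i_K)_\fn\neq0$ for some $i$;
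\item[(b)] there is a good Levi datum for $b$;
\item[(c)] $\rho_\fm$ is $b$-relevant.
\end{enumerate}

\emph{(a) implies (b).} Let $\fa\subset\cZ$ be the annihilator of $\Pi_J$. Every object of $\cU_J$ is killed by a power of $\fa$. By (Z3) and Nakayama's lemma, $M^i_K/\fn M^i_K\neq0$. This module lies in $\cU_J$ by Theorem \ref{Euler}(1), so $\fa\subset\fn$.

The $\cO$-algebra $\cZ/\fa$ is of finite type by (Z3), and it is flat because $\Pi_J$ is torsion-free. So its $\Flb$-point $\rho_\fm$ lifts to a $\Zlb$-point. Since $\Pi_J$ is finitely generated over $J(F)$, and admissible and faithful over $\cZ/\fa$, its fiber $\Pi_J\otimes_\cZ\Qlb$ at this point is nonzero. Any irreducible quotient $\tau$ of the fiber is unipotent and integral. By Lemma \ref{Levi}, there is a Levi datum with $J_{b_L}=J$. The representation $\delta^{-1}\otimes\tau$ shows that it is good.

\emph{(c) implies (b).} By Theorem \ref{discrete} and (Z2), there are a Levi datum $(L,b_L)$ and an Iwahori-spherical essentially square-integrable representation of $L(F)$ whose parameter is an unramified lift of $\rho_\fm$. Proposition \ref{key}(1) for $(L,b_L)$ shows that this datum is good.

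\emph{(b) implies (a) and (c).} Choose a good Levi datum $(L,b_L)$ with $\dim L$ minimal. Let $\varphi\colon W_F\to{}^LL(\Qlb)$ be the parameter of a representation as in the definition. Every member of $\Pi_\varphi$ is supercuspidal. Otherwise its supercuspidal support, which is unipotent and integral, would give a smaller good Levi datum, by Lemma \ref{Levi} and (Z2). So Proposition \ref{key}(2) applies to $(L,b_L)$ and $\varphi$.

It provides an Iwahori-spherical essentially square-integrable representation of $L(F)$ with parameter $\varphi$. The supercuspidal support $\chi$ of this representation is integral, so $\varphi_\chi$ is an unramified lift of $\rho_\fm$ by Lemma \ref{m and n}. Theorem \ref{discrete} now gives (c).

To prove (a), decompose the restriction of $V_\mu\otimes\Qlb$ to $\widehat L$ into irreducible representations $V^L_{\mu_j}$. A summand with $b_L\notin B(L,\mu_j)$ contributes nothing to $e_{K_L}$, because its weights do not map to $\kappa_L(b_L)$. Lemma \ref{descent} and \eqref{sum} therefore give
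\[
\sum_{\tau\in\Pi_\varphi}c_0(\tau)\,e_K(V_\mu,i_Q^J\tau)=c\sum_{j:\ b_L\in B(L,\mu_j)}\dim V^L_{\mu_j}.
\]
The right side is positive by Lemma \ref{weight}. So there is a $\tau\in\Pi_\varphi$ such that the integral representation $\tau'=\delta\otimes i_Q^J\tau$ satisfies $e_K(V_\mu,\tau')\neq0$. By Theorem \ref{Euler}(3),
\[
\Ext^j_{J(F)}(M^i_K\otimes\Qlb,\tau')\neq0
\]
for some $i$ and $j$. By (Z2), every element of $\cZ\setminus\fn$ acts on $\tau'$ by a nonzero scalar, so no such element kills $M^i_K$. As $M^i_K$ is finitely generated, this means that $(M^i_K)_\fn\neq0$. Theorem \ref{main} follows. \qed

\begin{rem}
For every parahoric subgroup $K'\subset K$, the conditions above are also equivalent to $(M^i_{K'})_\fn\neq0$ for some $i$. Indeed, the proof that (a) implies (b) works at level $K'$, and $M^i_K\otimes\Qlb$ is a direct summand of $M^i_{K'}\otimes\Qlb$. Our argument does not treat levels deeper than Iwahori.
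\end{rem}

\section{Proofs of the corollaries}
The field $F$ is again arbitrary.

\begin{proof}[Proof of Corollary \ref{generic}]
By Lemma \ref{Levi}, $J_b$ is quasi-split if and only if there is a Levi datum with $L=T$. In that case every $\rho_\fm$ is $b$-relevant. Suppose instead that $\rho_\fm$ is $b$-relevant by means of $L\neq T$ and $\phi$. Since $\phi^{\semi}$ factors through ${}^LT$ and $\phi$ is discrete, $\phi$ is nontrivial on $\SL_2$. So $q$ is an eigenvalue of $\phi^{\semi}(\Frob_F)$ on $\widehat{\mathfrak g}$. The eigenvalues on $\widehat{\mathfrak t}$ are roots of unity, so $q$ occurs on $\widehat{\mathfrak g}/\widehat{\mathfrak t}$. Reducing modulo $\ell$, we see that $\rho_\fm$ is not generic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{GLn}]
A Levi datum is a decomposition of the isocrystal into isoclinic summands. The discrete parameters of $\GL_h$ that are trivial on inertia are the unramified twists of the $h$-dimensional irreducible representation $S_h$ of $\SL_2$. The Frobenius eigenvalues of their semisimplifications form a string $\{a,qa,\dots,q^{h-1}a\}$. Strings can be cut into shorter strings, and they lift to characteristic $0$. So Theorem \ref{main} gives the criterion.

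Here the local model is smooth, and $\Psi_b$ is the constant sheaf $\bZ_\ell[d]$ on $X_\mu(b)$. The proof of Theorem \ref{Euler} gives
\[
H^i_c(\cM_{(G,b,\mu),K},\cO)/\ell\cong\sH_{2d-i}(X_\mu(b))/\ell .
\]
The right side vanishes for $i<2d-2\dim X_\mu(b)$. By (Z3) and Nakayama's lemma, the localized cohomology vanishes in these degrees too. For $i=2d-2\dim X_\mu(b)$, the right side is the permutation module on the irreducible components of top dimension. So it has a direct summand $\cInd_U^{J_b(F)}\cO/\ell$ with $U$ open and compact.

Suppose that $\fm$ satisfies the criterion. The parameter of an unramified character of a division algebra is a string \cite[1.0.3]{HKW}. So, by (Z2), $\cZ$ acts through $\rho_\fm$ on the representation of $J_b(F)$ induced from a suitable unramified $\Flb$-character of a minimal Levi subgroup. This representation has a nonzero $U$-fixed vector. Hence the localization of $\cInd_U^{J_b(F)}\cO/\ell$ at $\fn$ is nonzero.
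\end{proof}

\begin{proof}[Proof of Corollary \ref{GSp6}]
The group $J_b$ is the unitary similitude group of a quaternionic hermitian space of dimension $3$. So the Levi data have $L=\GL_2\times\GSp_2$ or $L=G$. Relevance is invariant under central twists, and so it depends only on the eigenvalues in the standard representation of $\widehat G=\mathrm{GSpin}_7$. The first Levi subgroup gives the first family.

Let $\epsilon$ be the unramified quadratic character. In the standard representation, the discrete parameters of $G$ that are trivial on inertia are the multiplicity-free sums of representations $S_h$ and $\epsilon S_h$, with $h$ odd, of total dimension $7$ and trivial determinant. There are three such sums:
\[
S_7,\qquad S_3\oplus\epsilon S_3\oplus\epsilon S_1,\qquad S_1\oplus\epsilon S_5\oplus\epsilon S_1 .
\]
The first two belong to the first family, with $a=q^2$ and $a=-1$. The third gives the remaining multiset.
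\end{proof}

\begin{thebibliography}{ACHTW}
\bibitem[ACHTW]{ACHTW} L. A'Campo, B. Hevesi, J. A. Thorne, D. Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.
\bibitem[Ans]{Ans} J. Ansch\"utz, \emph{Extending torsors on the punctured $\mathrm{Spec}(A_{\mathrm{inf}})$}, J. Reine Angew. Math. 783 (2022).
\bibitem[AGLR]{AGLR} J. Ansch\"utz, I. Gleason, J. Louren\c co, T. Richarz, \emph{On the $p$-adic theory of local models}, arXiv:2201.01234.
\bibitem[BS]{BS} B. Bhatt, P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
\bibitem[BR]{BR} C. Bonnaf\'e, R. Rouquier, \emph{Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig}, Publ. Math. IH\'ES 97 (2003).
\bibitem[BM]{BM} M. Brou\'e, J. Michel, \emph{Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini}, J. Reine Angew. Math. 395 (1989).
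\bibitem[CS]{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem[CO]{CO} D. Ciubotaru, E. Opdam, \emph{Formal degrees of unipotent discrete series representations and the exotic Fourier transform}, Proc. Lond. Math. Soc. 110 (2015).
\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. 37 (2024).
\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[Fu]{Fu} C. Fu, \emph{Stability of elliptic Fargues--Scholze $L$-packets}, arXiv:2501.00652.
\bibitem[GM]{GM} M. Geck, G. Malle, \emph{The character theory of finite groups of Lie type}, Cambridge Univ. Press, 2020.
\bibitem[Gle]{Gle} I. Gleason, \emph{On the geometric connected components of moduli spaces of $p$-adic shtukas and local Shimura varieties}, arXiv:2107.03579.
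\bibitem[GHILZ]{GHILZ} I. Gleason, L. Hamann, A. B. Ivanov, J. Louren\c co, K. Zou, \emph{On the schematic and analytic constructions of the local Langlands category}, arXiv:2606.02799.
\bibitem[GL]{GL} I. Gleason, J. Louren\c co, \emph{Tubular neighborhoods of local models}, Duke Math. J. 173 (2024).
\bibitem[Hai]{Hai} T. Haines, \emph{Dualities for root systems with automorphisms and applications to non-split groups}, Represent. Theory 22 (2018).
\bibitem[HL]{HL} L. Hamann, S. Y. Lee, \emph{Torsion vanishing for some Shimura varieties}, arXiv:2309.08705.
\bibitem[HKW]{HKW} D. Hansen, T. Kaletha, J. Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, Univ. Lecture Ser. 16, Amer. Math. Soc., 1999.
\bibitem[He14]{He14} X. He, \emph{Geometric and homological properties of affine Deligne--Lusztig varieties}, Ann. of Math. 179 (2014).
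\bibitem[He16]{He16} X. He, \emph{Kottwitz--Rapoport conjecture on unions of affine Deligne--Lusztig varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem[HN]{HN} X. He, S. Nie, \emph{Minimal length elements of extended affine Weyl groups}, Compos. Math. 150 (2014).
\bibitem[HZZ]{HZZ} X. He, R. Zhou, Y. Zhu, \emph{Stabilizers of irreducible components of affine Deligne--Lusztig varieties}, arXiv:2109.02594.
\bibitem[Hun]{Hun} R. C. Huntsinger, \emph{Vanishing of the leading term in Harish-Chandra's local character expansion}, Proc. Amer. Math. Soc. 124 (1996).
\bibitem[Kaz]{Kaz} D. Kazhdan, \emph{Cuspidal geometry of $p$-adic groups}, J. Analyse Math. 47 (1986).
\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).
\bibitem[Kos]{Kos} T. Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, arXiv:2106.10602.
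\bibitem[Liu]{Liu} K. Liu, \emph{On the non-generic part of cohomology of compact unitary Shimura varieties of signature $(1,n)$}, arXiv:2511.18629.
\bibitem[Lus84]{Lus84} G. Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Stud. 107, 1984.
\bibitem[Lus95]{Lus95} G. Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups}, Int. Math. Res. Not. (1995).
\bibitem[MP]{MP} A. Moy, G. Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996).
\bibitem[Ngu]{Ngu} K. H. Nguyen, \emph{Categorical local Langlands and torsion classes of some Shimura varieties}, arXiv:2505.10724.
\bibitem[Ree]{Ree} M. Reeder, \emph{Formal degrees and $L$-packets of unipotent discrete series representations of exceptional $p$-adic groups}, J. Reine Angew. Math. 520 (2000).
\bibitem[Rog]{Rog} J. Rogawski, \emph{An application of the building to orbital integrals}, Compos. Math. 42 (1980).
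\bibitem[SS]{SS} P. Schneider, U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).
\bibitem[Sch]{Sch} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[SW]{SW} P. Scholze, J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, 2020.
\bibitem[Sol]{Sol} M. Solleveld, \emph{On principal series representations of quasi-split reductive $p$-adic groups}, arXiv:2304.06418.
\bibitem[YZ]{YZ} X. Yang, X. Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.
\bibitem[Zhu]{Zhu} X. Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.
\end{thebibliography}

\end{document}
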